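# Disordered stealthy point processes and their largest holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stationary point process is stealthy if its structure factor vanishes on a ball $|k|<K$. Disordered stealthy patterns are widely simulated in physics, but the standard rigorous examples are crystals and quasicrystals. We ask how disordered a stealthy process can be, and how large its holes can be. In every dimension $d\ge2$, we construct isotropic hardcore stealthy processes whose correlations of all orders decay like $e^{-\omega(r)}$, for any concave rate $\omega$ with $\int_1^\infty\omega(r)r^{-2}dr<\infty$. The conditions on $d$ and on $\omega$ are both necessary. We also show that the supremum of the hole radii is exactly $2j_{d/2-1}/K$, where $j_\nu$ is the first positive zero of the Bessel function $J_\nu$, and that these disordered processes approach it. In the plane, this exceeds the value $3\pi/(2K)$ suggested by simulations.

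## 1. Introduction

Hyperuniform point processes were singled out by Torquato and Stillinger [19] as those whose structure factor $S(k)$ vanishes at $k=0$. The extreme case, where $S$ vanishes on a whole ball $|k|<K$, is called stealthy [3, 20]. Such a pattern produces no single scattering of long waves. Lattices are stealthy, but numerical optimization also yields stealthy patterns that look isotropic and have no Bragg peaks. They are used to design photonic band gaps [8] and dense transparent materials [17].

These disordered patterns are computed in finite periodic boxes. In infinite volume, the standard examples are unions of shifted lattices and Fourier quasicrystals [2, 15], whose spectrum is purely atomic. Matching moments in the cells of a tiling makes $S$ vanish to high order at the origin [10], but does not open a gap. Moreover, Ghosh and Lebowitz [11] proved that a stealthy process is very rigid: its restriction to a bounded set is determined by the points outside. To the best of our knowledge, it has remained open whether a stealthy point process can be mixing; see the discussion in [16].

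A second question concerns empty regions. Zhang, Stillinger and Torquato [23] conjectured that stealthy processes have bounded holes, and their simulations for $d\le3$ suggested the maximal radius $(d+1)\pi/(2K)$. A bound of order $1/K$ is proved in [11], without the optimal constant.

Our starting point is the study of repulsiveness by Biscio and Lavancier [4]. They measure the global repulsiveness of a process with intensity $\rho$ and pair correlation function $g$ by $\int(1-g)=(1-S(0))/\rho$, so that hyperuniform processes are the most repulsive ones. To find the most locally repulsive determinantal kernel with a given range, they write it as a convolution square $u*u$ and minimize $\int|\nabla u|^2$, following [6]. We use this idea with space and frequency exchanged, the gap $K$ playing the role of the range.

To quantify disorder, we call *rate function* a continuous, concave and unbounded function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. It is then increasing and subadditive. A *test function at $a$* is a 1-Lipschitz function vanishing outside the open ball $B(a,1)$. We write $X(f)=\sum_{x\in X}f(x)$.

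**Definition 1.1.** A point process $X$ is *$\omega$-mixing* if there is a constant $C$ such that
$$\Big|\operatorname{Cov}\Big(\prod_{i=1}^nX(f_i),\ \prod_{j=1}^mX(f'_j)\Big)\Big|\le C^{n+m}e^{-\omega(r)}$$
whenever $n,m\ge1$, $f_i$ is a test function at $a_i$, $f'_j$ is a test function at $a'_j$, and $|a_i-a'_j|\ge r$ for all $i,j$.

**Definition 1.2.** The *hole radius* of a stationary point process $X$ is
$$R(X)=\sup\{r>0:\ P(X\cap B(0,r)=\emptyset)>0\}.$$

We determine exactly which rates $\omega$ are possible for a stealthy process, and we find the supremum of $R(X)$. Our processes exist for all sufficiently large intensities. We do not determine the smallest such intensity, nor do we study the particular ground-state ensembles of [20].

Section 2 contains the basic facts on stealthy processes. Section 3 deals with disorder and Section 4 with holes. Section 5 describes the family of processes behind both results. All proofs are given in Section 6.

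## 2. Stealthy point processes

We use the Fourier transform $\mathcal F(f)(k)=\int f(x)e^{-ik\cdot x}dx$. Let $\mathcal B_K$ be the space of real Schwartz functions whose Fourier transform has compact support in $B(0,K)$.

**Condition $\mathcal S(\rho,K)$.** The point process $X$ on $\mathbb R^d$ is simple and stationary, with intensity $\rho\in(0,\infty)$, and for every $f\in\mathcal B_K$,
$$X(f)=\rho\int f\qquad\text{almost surely.}\tag{2.1}$$

For example, by the Poisson summation formula, the uniformly shifted lattice $(2\pi/K)\mathbb Z^d$ satisfies this condition with $\rho=(K/2\pi)^d$.

Applying (2.1) to translates of a function $f\ge\mathbf 1_{B(0,2)}$ shows that the number of points in a unit ball is bounded by a deterministic constant, as observed in [11]. In particular, $X$ has a spectral measure $S$, defined by
$$\operatorname{Var}X(f)=\frac{\rho}{(2\pi)^d}\int|\mathcal F(f)|^2\,dS,$$
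and (2.1) means that $S(B(0,K))=0$. The structure factor is the density of $S$, when it exists.

Recall that $X$ is *mixing* if $\operatorname{Cov}(F(X),F'(X+x))\to0$ as $|x|\to\infty$, for all square integrable functionals $F,F'$. Definition 1.1 implies this property and, for fast rates, the absence of Bragg peaks in a strong form.

**Proposition 2.1.** *If $X$ satisfies $\mathcal S(\rho,K)$ and is $\omega$-mixing, then $X$ is mixing. If moreover $\omega(r)/\log r\to\infty$, then $S$ has a $C^\infty$ density.*

## 3. Most disordered stealthy processes

There are two obstructions to disorder. The first is specific to the line and goes back to Aizenman, Goldstein and Lebowitz [1]. The second is an uncertainty principle and involves the following condition.

**Condition $\mathcal I$.** The rate function $\omega$ satisfies $\int_1^\infty\omega(r)r^{-2}\,dr<\infty$.

**Proposition 3.1.** *Let $X$ satisfy $\mathcal S(\rho,K)$.*

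1. *If $d=1$, then $X$ is not mixing.*
2. *If $X$ is $\omega$-mixing, then $\omega$ satisfies $\mathcal I$.*

Our main result is that there is no other obstruction.

**Proposition 3.2.** *Let $d\ge2$ and $K>0$, and let $\omega$ satisfy $\mathcal I$. For every sufficiently large $\rho$, there is an isotropic hardcore point process that satisfies $\mathcal S(\rho,K)$ and is $\omega$-mixing.*

Propositions 2.1, 3.1 and 3.2 give the following characterization.

**Corollary 3.3.** *An $\omega$-mixing stealthy point process on $\mathbb R^d$ exists if and only if $d\ge2$ and $\omega$ satisfies $\mathcal I$. In particular, for $d\ge2$ there are isotropic mixing stealthy processes with a $C^\infty$ structure factor.*

Thus the decay $\exp(-r^\alpha)$ is possible for every $\alpha<1$, while exponential decay is not. In physics, the strength of the constraint is measured by $\chi=|B(0,K)|/(2d\rho(2\pi)^d)$. Proposition 3.2 covers an interval $0<\chi\le\chi_0$. Simulations indicate disorder up to $\chi=1/2$ [20], which our method does not reach.

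## 4. Largest holes of stealthy processes

Put $\nu=d/2-1$. Let $u$ be a smooth real radial function with compact support in $B(0,K/2)$. Then $u*u$ has compact support in $B(0,K)$, so (2.1) applies to both $\mathcal F(u)^2$ and $|x|^2\mathcal F(u)^2$. Hence the mean of $|x|^2$ over the points of $X$, with weights $\mathcal F(u)(x)^2$, is deterministic and equals $\int|\nabla u|^2/\int u^2$. This is the quotient minimized in [4, 6], and its minimum bounds the distance to the nearest point.

**Proposition 4.1.** *If $X$ satisfies $\mathcal S(\rho,K)$, then $R(X)\le2j_\nu/K$.*

This argument is the Euclidean form of Yudin's bound on the covering radius of a design [22]. The underlying extremal problem for band-limited functions was solved by Gorbachev [12], using a quadrature formula carried by concentric spheres. These works do not tell whether a stationary process of unit masses can approach the bound. We show that it can, even under the strongest possible mixing.

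**Proposition 4.2.** *Let $d\ge2$ and $0<R<2j_\nu/K$, and let $\omega$ satisfy $\mathcal I$. For every sufficiently large $\rho$, the process in Proposition 3.2 can be chosen with $R(X)\ge R$.*

For $d=1$, the shifted lattice of Section 2 has hole radius $\pi/K=2j_{-1/2}/K$. We therefore obtain the optimal constant in all dimensions.

**Corollary 4.3.** *For $d\ge1$, the supremum of $R(X)$ over all processes satisfying $\mathcal S(\rho,K)$ for some $\rho$ is $2j_{d/2-1}/K$.*

The comparison with the formula suggested in [23] is as follows.

| $d$ | 1 | 2 | 3 | 4 |
|---|---|---|---|---|
| $2j_{d/2-1}$ | $\pi$ | $4.809\ldots$ | $2\pi$ | $7.663\ldots$ |
| $(d+1)\pi/2$ | $\pi$ | $4.712\ldots$ | $2\pi$ | $7.853\ldots$ |

That formula is thus exact for $d=1$ and $d=3$, but it is not an upper bound in the plane.

## 5. A family of disordered stealthy processes

We cut space into large random cells, fill each cell according to a density that has a hole, and move the points slightly so that (2.1) holds exactly. Moving well spread points to obtain an exact equal-weight quadrature is familiar for spherical designs [5], and our iteration is a nonlinear analogue of those used in irregular sampling [7]. The main difficulty is to give each cell an integer number of points, with rounding errors that neither accumulate nor create long-range dependence.

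In this section, $d$, $K$, $R$ and $\omega$ are as in Proposition 4.2. Adding $\sqrt r$ to $\omega$, we may assume $\omega(r)\ge\sqrt r$. We fix $K'>K$ and $R_1$ such that $R<R_1<2j_\nu/K'$, and we put
$$v(x)=e^{-4\omega(|x|)},\qquad w(x)=v(x)(1+|x|)^{-d-2}.$$
By subadditivity,
$$v(x)v(y)\le v(x+y),\qquad w*w\le Cw,\qquad \sup_{|y|\le s}w(x+y)\le C_sw(x).\tag{5.1}$$
For a $C^1$ function or vector field $\xi$, we write $|\xi|_1=|\xi|+|\nabla\xi|$ and $\|\xi\|=\sup|\xi|_1$. A function, measure or vector field is called radial if it is invariant under the natural action of $O(d)$.

### 5.1. A filter and a density with a hole

As in [4, Proposition 4.1], we localize the kernel whose Fourier transform is the indicator of a ball. Here the convolution square used for this purpose lives in frequency space.

**Proposition 5.1.** *There is a radial $\varphi\in\mathcal B_{K'}$ with $\mathcal F(\varphi)=1$ on $B(0,K)$, whose derivatives of order $n\ge0$ along unit vectors are bounded by $C^{n+1}w$. Moreover, for all $s,\varepsilon_0>0$, there is a finite radial signed measure $b$ on $\{2s\le|x|\le3s\}$ such that $|\varphi-b*\varphi|_1\le\varepsilon_0w$.*

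**Proposition 5.2.** *There are a radial function $\lambda_0\ge0$ and a radial vector field $V$, with $\|\lambda_0\|+\|V\|<\infty$, such that $\lambda_0=0$ on $B(0,R_1)$, $\lambda_0\to1$ at infinity, and*
$$\operatorname{div}V=\lambda_0-1,\qquad\varphi*V=0.$$

We fix $R_2\ge1$ such that $\lambda_0\ge3/4$ outside $B(0,R_2/2)$. We then fix $b$ as in Proposition 5.1, with $s=R_2$ and $\varepsilon_0^{-1}=6\int(1+|x|)^{-d-2}dx$. Finally, $\zeta$ is a smooth radial function with values in $[0,1]$, equal to 1 on $B(0,2/3)$ and with compact support in $B(0,1)$.

### 5.2. Random cells and their points

This step depends on the parameters $L\ge10R_2$, $\varepsilon\in(0,1]$, $\rho$ and $\delta>0$.

*The cells.* Let $\Pi_1,\Pi_2,\dots$ be independent Poisson processes with unit intensity. Each point $p$ carries an i.i.d. sequence of *candidates*, uniform in $B(p,2)$. Each candidate carries an independent sequence of uniform marks, for later use. We denote this marked collection by $\Pi$. A point of $\Pi_n$ is *active* if no other point of $\Pi_n$ lies within distance $2L+4$.

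Start from $Z_0=\emptyset$. In round $n$, each active $p\in\Pi_n$ examines its candidates in order. It accepts those at distance more than $2L$ from $Z_{n-1}$ and from the candidates it has already accepted. Adding all accepted points to $Z_{n-1}$ gives $Z_n$. Let $Z=\bigcup_nZ_n$, and let $Q_z$ be the Voronoi cell of $z\in Z$. We show in Section 6.6 that
$$B(z,L)\subset Q_z\subset\overline B(z,2L).\tag{5.2}$$

*The number of points.* Two points of $Z$ form an *edge* if their distance is less than $6L$. Three points form a *triangle* if each pair is an edge. A point lies on at most $7^d$ edges. For an edge $\{z,z'\}$, define the surface integral
$$\theta^0_{zz'}=-\frac\rho d\int_{Q_z\cap Q_{z'}}x\cdot\frac{z'-z}{|z'-z|}\,d\mathcal H^{d-1}(x).$$
Then $\theta^0$ is antisymmetric, and the divergence theorem gives
$$\sum_{z'}\theta^0_{zz'}=-\rho|Q_z|.\tag{5.3}$$

Orient each triangle, and add to $\theta^0$ a constant flow around it. The values of these flows are independent and uniform in $[0,1]$. Let $\theta_{zz'}=-\theta_{z'z}\in[-1/2,1/2]$ be the result reduced modulo 1, with a fair coin to decide between $\pm1/2$. A flow around a triangle has no divergence, so by (5.3),
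$$n_z=\rho|Q_z|+\sum_{z'}\theta_{zz'}\tag{5.4}$$
is an integer.

This mimics the definition of vortex charges from angles in lattice spin models. The flow $\theta^0$ is local, but it depends on the choice of the origin. The random flows remove this dependence from the *law* of $\theta$ when $d\ge2$.

*The positions.* Put
$$W(x)=\sum_{z\in Z}\zeta\Big(\frac{x-z}L\Big)V(x-z),\qquad\lambda=1+\operatorname{div}W.$$
For $z+x\in Q_z$, we have
$$\lambda(z+x)=1+\zeta(x/L)(\lambda_0(x)-1)+L^{-1}\nabla\zeta(x/L)\cdot V(x).$$
Hence $\lambda=\lambda_0(\cdot-z)$ on $B(z,L/2)$, $\int_{Q_z}\lambda=|Q_z|$, and $\|\lambda\|$ is bounded uniformly in $L$. We take $L$ large enough that $\lambda\ge1/2$ outside the balls $B(z,R_2/2)$. In particular $\lambda\ge0$.

Independently for each $z$, let $Y_z$ consist of $n_z$ i.i.d. points with density $\lambda/|Q_z|$ on $Q_z$, conditioned on the following two properties.

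(a) The signed measure $\sigma_z=\rho^{-1}\sum_{x\in Y_z}\delta_x-\lambda\mathbf 1_{Q_z}dx$ satisfies $|\sigma_z(f)|\le\varepsilon\sup_{Q_z}|f|_1$ for all $C^1$ functions $f$.

(b) The points are at distance at least $\delta$ from each other and from $\partial Q_z$.

Put $Y=\bigcup_zY_z$ and $\mathcal D=(Z,\theta,Y)$. The random choices attached to a cell, an edge or a triangle are made with distinct marks of its lexicographically first vertex. Thus $\mathcal D$ is a function of $\Pi$. Two such triples *coincide in a ball* if they have the same points there, and the same flow on the edges with both ends there.

**Proposition 5.3.** *Given $L$ and $\varepsilon$, for every sufficiently large $\rho$ there is $\delta>0$ such that $\mathcal D$ is well defined and has the following properties.*

1. *Its law is invariant under all isometries of $\mathbb R^d$.*
2. *If $\mathcal D'$ is obtained by resampling $\Pi$ outside $B(a,r)$, then $\mathcal D$ and $\mathcal D'$ coincide in $B(a,r/2)$ with probability at least $1-Ce^{-cr}$, where $C,c>0$ do not depend on $a$ or $r$.*

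### 5.3. The displacement

For $x,x'\in\mathbb R^d$, consider the vector field
$$P_{x,x'}(y)=(x'-x)\int_0^1\varphi\big(y-x-t(x'-x)\big)\,dt.$$
If $f\in\mathcal B_K$, then $\varphi*\nabla f=\nabla f$, so that
$$f(x')-f(x)=\int\nabla f\cdot P_{x,x'}.\tag{5.5}$$

Let $\mu=\rho^{-1}\sum_{x\in Y}\delta_x$ and $\zeta_Z=\sum_z\zeta((\cdot-z)/R_2)$. For a vector field $\xi$, put
$$A\xi=\frac{(1-\zeta_Z)\xi+b*(\zeta_Z\xi)}\lambda.$$
The numerator vanishes on the balls $B(z,2R_2/3)$, where we set $A\xi=0$. The term involving $b$ transfers the correction from a hole, where there is no point to move, to a surrounding annulus. Finally, define
$$G=\sum_z\int P_{z,x}\,\sigma_z(dx)+\frac1\rho\sum_{\{z,z'\}}\theta_{zz'}P_{z',z}-\varphi*W,$$
where the second sum is over edges, and
$$\Psi\xi=\varphi*\xi-\int P_{x,\,x+A\xi(x)}\,\mu(dx)-G.$$

**Proposition 5.4.** *One can choose $L$ and $\varepsilon$ so that, for all sufficiently large $\rho$ and every realization of $\mathcal D$, the iterates $\Psi^n0$ converge to a fixed point $\xi$ of $\Psi$. The field $U=A\xi$ and the configuration*
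$$X=\{x+U(x):\ x\in Y\}$$
*have the following properties.*

1. *$\|U\|\le\min(1,R_1-R)/2$.*
2. *$X(f)=\rho\int f$ for all $f\in\mathcal B_K$.*
3. *If $\mathcal D$ and $\mathcal D'$ coincide in $B(a,r)$, the corresponding configurations satisfy $|X(f)-X'(f)|\le Ce^{-4\omega(r)}$ for every test function $f$ at $a$. The constant does not depend on $a$, $r$, $f$ or the realizations.*

## 6. Proofs

### 6.1. Proof of Proposition 2.1

The polynomials in the variables $X(f)$, where $f$ ranges over test functions, form an algebra of bounded random variables that generates the $\sigma$-field of $X$. This algebra is therefore dense in $L^2$. Definition 1.1 gives the mixing property for its elements, and the general case follows by approximation.

For a test function $f$, put
$$c_f(x)=\operatorname{Cov}\big(X(f),X(f(\cdot-x))\big)=\frac\rho{(2\pi)^d}\int e^{ik\cdot x}|\mathcal F(f)(k)|^2\,S(dk).\tag{6.1}$$
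We have $|c_f(x)|\le Ce^{-\omega(|x|)}$. If $\omega(r)/\log r\to\infty$, then $c_f$ decays faster than any power, so $|\mathcal F(f)|^2S$ has a smooth density. Since $\mathcal F(f)$ is smooth and can be chosen nonzero at any given point, $S$ has a smooth density. ∎

### 6.2. Proof of Proposition 3.1

Let $d=1$, and take $\phi\in\mathcal B_K$ with $\int\phi=1$. The function $h=\mathbf 1_{(0,\infty)}-\phi*\mathbf 1_{(0,\infty)}$ is bounded and rapidly decreasing. For $t>0$, we have $\phi*\mathbf 1_{(0,t]}\in\mathcal B_K$, so (2.1) yields
$$X(h)-X(h(\cdot-t))=X(\mathbf 1_{(0,t]})-\rho t.$$
The first term on the right is an integer. Hence $F_t=\exp\big(2\pi iX(h(\cdot-t))\big)$ satisfies $E(F_t\overline{F_0})=e^{2\pi i\rho t}$. This has no limit as $t\to\infty$, so $X$ is not mixing.

The second assertion relies on the following result.

**Theorem 6.1 (Levinson [18]).** *Let $\omega$ be nondecreasing with $\int_1^\infty\omega(t)t^{-2}dt=\infty$. If $F\in L^1(\mathbb R)$ satisfies $|F(t)|\le Ce^{-\omega(|t|)}$ and $\mathcal F(F)$ vanishes on an interval, then $F=0$ almost everywhere.*

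Suppose that $X$ is $\omega$-mixing and that $\mathcal I$ fails. Let $f$ be a test function, and take $\psi\in\mathcal B_{K/2}$ with $\psi(0)=1$. By (6.1), $\mathcal F(c_f\psi)$ vanishes on $B(0,K/2)$.

For a unit vector $e$, let $F(t)$ be the integral of $c_f\psi$ over the hyperplane $x\cdot e=t$. This function is integrable and bounded by $Ce^{-\omega(|t|)}$, and its Fourier transform is $s\mapsto\mathcal F(c_f\psi)(se)$. By Theorem 6.1, it vanishes. As $e$ is arbitrary, $c_f\psi=0$, and so $\operatorname{Var}X(f)=c_f(0)=0$.

Now choose $f\ge0$ nonzero, with support of volume less than $1/\rho$. Then $X(f)$ has positive mean and vanishes with positive probability, a contradiction. ∎

### 6.3. Proof of Proposition 4.1

Let $r>2j_\nu/K$. The first Dirichlet eigenvalue of $B(0,K/2)$ is $(2j_\nu/K)^2$, with a radial eigenfunction. So there is a real radial $u\in C_c^\infty(B(0,K/2))$ with $\int|\nabla u|^2<r^2\int u^2$. Put
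$$f(x)=(r^2-|x|^2)\,\mathcal F(u)(x)^2.$$
Then $\mathcal F(f)=(2\pi)^d(r^2+\Delta)(u*u)$, so $f\in\mathcal B_K$. By (2.1) and Parseval's identity,
$$X(f)=\rho(2\pi)^d\int\big(r^2u^2-|\nabla u|^2\big)>0\qquad\text{almost surely.}$$
Since $f\le0$ outside $B(0,r)$, this ball almost surely contains a point of $X$. ∎

### 6.4. Proof of Proposition 5.1

**Theorem 6.2 (Ingham [14]).** *If a rate function $\omega_1$ satisfies $\mathcal I$, then for every $\gamma>0$ there is a nonzero continuous function $\psi_1$ on $\mathbb R$, with Fourier transform supported in $[-\gamma,\gamma]$, such that $|\psi_1(t)|\le Ce^{-\omega_1(|t|)}$.*

We apply this to $\omega_1(r)=4\omega(r)+(d+2)\log(1+r)$. After a translation and a normalization, $\psi_1(0)=1$. The derivative $\psi_1'$ is bounded, because $\mathcal F(\psi_1)$ is bounded and has compact support.

Let $\psi$ be the average over $O(d)$ of $\prod_i|\psi_1(x_i)|^2$. Then $\psi(0)=1$, and $\mathcal F(\psi)$ is supported in $\overline B(0,2\gamma\sqrt d)$. Since $\sum_i\omega_1(|x_i|)\ge\omega_1(|x|)$, we also have $|\psi|_1\le Cw$.

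For $t>0$, the function $\varphi_t=\psi\,\mathcal F^{-1}(\mathbf 1_{B(0,t)})$ satisfies $|\varphi_t|_1\le C_tw$. Its Fourier transform equals 1 for $|k|<t-2\gamma\sqrt d$ and 0 for $|k|>t+2\gamma\sqrt d$. Choose $4\gamma\sqrt d<K'-K$ and $\varphi=\varphi_{(K+K')/2}$. As $\mathcal F(\varphi_{2K'})=1$ on the support of $\mathcal F(\varphi)$,
$$\partial_{e_1}\cdots\partial_{e_n}\varphi=\varphi*\partial_{e_1}\varphi_{2K'}*\cdots*\partial_{e_n}\varphi_{2K'}.$$
The bound $C^{n+1}w$ follows from (5.1). It implies that $\varphi$ is a Schwartz function, because $\omega(r)\ge\sqrt r$.

To construct $b$, take distinct $t_1,\dots,t_n\in[2s,3s]$, and let $c_1,\dots,c_n$ be the values at 0 of the associated Lagrange basis polynomials. Let $\phi$ be $\varphi$ or one of its first partial derivatives. The Lagrange remainder formula and (5.1) give, for every unit vector $e$,
$$\Big|\phi(x)-\sum_{i=1}^nc_i\phi(x-t_ie)\Big|\le\frac{(3s)^n}{n!}\,C^{n+2}C_{3s}\,w(x).$$
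The coefficient of $w(x)$ tends to 0 as $n\to\infty$. For $n$ large, we take for $b$ the average of $\sum_ic_i\delta_{t_ie}$ over $e$. ∎

### 6.5. Proof of Proposition 5.2

Let $j_{\nu,l}$, $l\ge1$, be the positive zeros of $J_\nu$, and put
$$r_l=\frac{2j_{\nu,l}}{K'},\qquad a_l=\frac2{j_{\nu,l}^2\,J_\nu'(j_{\nu,l})^2}.$$
The asymptotics of Bessel functions [21] give $r_l\sim2\pi l/K'$ and $a_l\sim1/l$.

**Theorem 6.3 (Frappier and Olivier [9], Grozev and Rahman [13]).** *If $F$ is an even entire function of exponential type at most $K'$ and $r^{d-1}F(r)$ is integrable on $(0,\infty)$, then*
$$\int_0^\infty F(r)r^{d-1}dr=\sum_{l\ge1}a_lr_l^dF(r_l).$$

Let $f\in\mathcal B_{K'}$ and $F(r)=\int_{\mathbb S^{d-1}}f(re)\,de$. For $0<s\le1$, the theorem applies to $F(s\,\cdot)$ and gives
$$s^{-d}\int f=\sum_la_lr_l^dF(sr_l).$$
Since $R_1<r_1$, we can choose a smooth $\beta\ge0$ with compact support in $(R_1/r_1,1)$ and $\int\beta(s)\,ds/s=1$. Multiplying the last identity by $s^{d-1}\beta(s)$ and integrating, we obtain
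$$\int f=\int f\lambda_0,\qquad\text{where}\quad\lambda_0(x)=\sum_la_l\,\beta(|x|/r_l).\tag{6.2}$$
The function $\lambda_0$ is smooth, nonnegative, and zero on $B(0,R_1)$. Its gradient is bounded because $\sum a_l/r_l<\infty$. By the asymptotics of $r_l$ and $a_l$, the series behaves as a Riemann sum when $|x|\to\infty$, with limit $\int\beta(1/t)\,dt/t=1$.

Applying (6.2) to the translates of $\varphi$ gives $\varphi*(\lambda_0-1)=0$. The vector field
$$\Gamma(x)=\frac{x}{|\mathbb S^{d-1}|\,|x|^d}\int_{|y|>|x|}\varphi(y)\,dy$$
is integrable, and $\operatorname{div}\Gamma=\delta_0-\varphi$. Hence $V=\Gamma*(\lambda_0-1)$ has the required properties. ∎

### 6.6. Proof of Proposition 5.3

*Step 1: the cells.* Candidates of distinct active points of $\Pi_n$ are more than $2L$ apart, so the same holds for any two points of $Z$. The candidates of an active $p\in\Pi_n$ are almost surely dense in $B(p,2)$. After round $n$, every point of this ball is therefore within distance $2L$ of $Z_n$, and no later point is accepted in it.

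A given unit ball contains an active point of $\Pi_n$ with some probability $q>0$, independently over $n$. Consequently, almost surely every point of $\mathbb R^d$ is within distance $2L$ of $Z$, which proves (5.2). A union bound also gives
$$P\big(Z\cap B(a,r)\ne Z_n\cap B(a,r)\big)\le C(1+r)^d(1-q)^n.\tag{6.3}$$

*Step 2: the conditioning.* By (5.4), $|n_z-\rho|Q_z||\le7^d$, so $n_z\ge1$ for large $\rho$. Split $Q_z$ into at most $N=N(L,\eta)$ pieces of diameter at most $\eta\le1$. Before conditioning, the number of points in a piece $D$ has mean $\rho\int_D\lambda+O(1)$ and variance at most $C_L\rho$.

By Chebyshev's inequality, for large $\rho$, all pieces satisfy $|\sigma_z(D)|\le\eta/N$ with probability at least $3/4$. As $Q_z$ is convex, this implies $|\sigma_z(f)|\le C_L\eta\sup_{Q_z}|f|_1$, which is (a) for a suitable $\eta$.

Once $\rho$ is fixed, (b) fails with probability at most $C_{L,\rho}\,\delta$. Indeed, the density is bounded, and the points of $Q_z$ within distance $\delta$ of its boundary fill a volume at most $C_L\delta$. For small $\delta$, the conditioning event thus has probability at least $1/2$. All these bounds are uniform in $z$ and $(Z,\theta)$.

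*Step 3: invariance.* The law of $Z$ is invariant under isometries, and the conditional law of $Y$ given $(Z,\theta)$ is equivariant. It remains to prove that the conditional law of $\theta$ modulo 1 given $Z$ is equivariant.

We compute its Fourier coefficients. Let $m$ be an antisymmetric integer function on the edges, with finite support, and put $\langle m,\theta\rangle=\sum_{\{z,z'\}}m_{zz'}\theta_{zz'}$. Averaging over the uniform flows gives
$$E\big(e^{2\pi i\langle m,\theta\rangle}\,\big|\,Z\big)=\begin{cases}e^{2\pi i\langle m,\theta^0\rangle}&\text{if $m$ sums to zero around every triangle,}\\0&\text{otherwise.}\end{cases}\tag{6.4}$$

Assume the first case, and set $m_{zz}=0$. The balls $B_z=B(z,3L)$ cover $\mathbb R^d$, and two of them meet exactly when their centres form an edge. Take a subordinate smooth partition of unity $(\pi_z)$, and put $H_z=\sum_{z''}m_{zz''}\pi_{z''}$ on $B_z$. The condition on triangles gives
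$$H_z-H_{z'}=m_{zz'}\qquad\text{on }B_z\cap B_{z'}.$$
The gradients $\nabla H_z$ therefore define a single curl-free field on $\mathbb R^d$, with compact support. It is the gradient of a function $H$. Since $d\ge2$, the complement of a ball is connected, so we may choose $H$ with compact support.

Now $H_z-H$ equals a constant $h(z)$ on $B_z$. The function $h$ has finite support and satisfies $m_{zz'}=h(z)-h(z')$, and these two properties determine it. By (5.3),
$$\langle m,\theta^0\rangle=\sum_zh(z)\sum_{z'}\theta^0_{zz'}=-\rho\sum_zh(z)|Q_z|.$$
Hence (6.4) depends only on the graph and on the volumes of the cells. This proves assertion 1.

*Step 4: locality.* By induction on $n$, the marked set $Z_n\cap B(a,s)$ is determined by $\Pi$ in $B(a,s+n(2L+7))$. Take $n=\lfloor r/(8L+28)\rfloor$, and apply (6.3) to both $Z$ and $Z'$. With probability at least $1-Ce^{-cr}$, these marked sets agree in $B(a,3r/4)$.

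The restriction of $\mathcal D$ to a ball is determined by the marked points of $Z$ within a fixed distance of that ball. This proves assertion 2 for large $r$, and for all $r$ after increasing $C$. ∎

### 6.7. Proof of Proposition 5.4

Put $\xi^*(y)=\sup_xv(y-x)|\xi|_1(x)$, so that $\sup\xi^*=\|\xi\|$. By (5.1),
$$|\xi'|_1\le c\,\xi^*\ \text{everywhere}\quad\Longrightarrow\quad(\xi')^*\le c\,\xi^*.\tag{6.5}$$
Moreover, if a positive measure $\tau$ gives mass at most $c$ to each unit ball, then
$$\int w(y-x)|\xi|_1(x)\,\tau(dx)\le Cc\,\xi^*(y).\tag{6.6}$$
The proof rests on two lemmas.

**Lemma 6.4.** *For $f\in\mathcal B_K$, we have $\mu(f)-\int f=\int\nabla f\cdot G$. Moreover,*
$$\|G\|\le C/L+C_L(\varepsilon+1/\rho).$$

**Lemma 6.5.** *There is a constant $M$ such that $|A\xi|_1\le M\xi^*$. If $\|\xi\|,\|\xi'\|\le\kappa\le1/M$, then*
$$(\Psi\xi-\Psi\xi')^*\le\big(\tfrac16+C_LM\varepsilon+CM^2\kappa\big)(\xi-\xi')^*.$$

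In both lemmas, no constant depends on $\varepsilon$, $\rho$, $\kappa$ or the realization, and only $C_L$ depends on $L$.

*The fixed point.* We choose the parameters in the following order.

- Take $\kappa$ with $CM^2\kappa\le1/6$ and $M\kappa\le\min(1,R_1-R)/2$.
- Take $L$ large, with $C/L\le\kappa/4$.
- Take $\varepsilon$ with $C_LM\varepsilon\le1/6$ and $C_L\varepsilon\le\kappa/8$.
- Take any $\rho\ge8C_L/\kappa$ allowed by Proposition 5.3.

Then $\|\Psi0\|=\|G\|\le\kappa/2$, and on the ball $\|\xi\|\le\kappa$,
$$(\Psi\xi-\Psi\xi')^*\le\tfrac12(\xi-\xi')^*.\tag{6.7}$$
Thus $\Psi$ is a contraction of this ball, and $\Psi^n0$ converges to a fixed point $\xi$. Assertion 1 follows from $\|U\|\le M\kappa$. In particular, $x\mapsto x+U(x)$ is injective.

*Stealthiness.* Let $f\in\mathcal B_K$. By (5.5), Lemma 6.4 and the equation $\Psi\xi=\xi$,
$$\frac1\rho X(f)-\int f=\int\nabla f\cdot\Big(\int P_{x,x+U(x)}\,\mu(dx)+G\Big)=\int\nabla f\cdot(\varphi*\xi-\xi).$$
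The last integral vanishes, because $\varphi$ is even and $\varphi*\nabla f=\nabla f$. This is assertion 2.

*Locality.* Constants may now depend on all the parameters. Since $X(f)$ is bounded, we may assume $r\ge10L+2$. We mark with a prime the objects built from $\mathcal D'$.

The difference $\Psi\xi'-\Psi'\xi'$ consists of sums and integrals indexed by points $x$, where an edge is indexed by one of its ends. The index measures are Lebesgue measure, $\mu$, $\mu'$ and the counting measures of $Z$ and $Z'$, all uniformly bounded on unit balls. The terms indexed in $B(a,r-10L)$ cancel. Every other term is bounded at $y$, together with its gradient, by $Cw(y-x)$. As $v(a-y)v(y-x)\le v(a-x)$, we get
$$(\Psi\xi'-\Psi'\xi')^*(a)\le C\sup_{|x-a|\ge r-10L}v(a-x)\le Ce^{-4\omega(r)}.$$
Write $\xi-\xi'=(\Psi\xi-\Psi\xi')+(\Psi\xi'-\Psi'\xi')$. By (6.7), it follows that $(\xi-\xi')^*(a)\le2Ce^{-4\omega(r)}$.

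On $B(a,2)$, we have $Y=Y'$ and $U-U'=A(\xi-\xi')$. Since the displacements are at most $1/2$,
$$|X(f)-X'(f)|\le\sum_{x\in Y\cap B(a,2)}|U(x)-U'(x)|\le C(\xi-\xi')^*(a).$$
This proves assertion 3. ∎

**Proof of Lemma 6.4.** We have $\mu-dx=\sum_z\sigma_z+(\operatorname{div}W)\,dx$. By (5.4), $\sigma_z$ has total mass $\rho^{-1}\sum_{z'}\theta_{zz'}$. Therefore
$$\mu(f)-\int f=\sum_z\int\big(f(x)-f(z)\big)\sigma_z(dx)+\frac1\rho\sum_{\{z,z'\}}\theta_{zz'}\big(f(z)-f(z')\big)-\int\nabla f\cdot W.$$
The identity follows from (5.5) and $\varphi*\nabla f=\nabla f$.

As functions of $x\in Q_z$, both $P_{z,x}(y)$ and $\nabla_yP_{z,x}(y)$ have $C^1$ norm at most $C_Lw(y-z)$. By (a), the first term of $G$ has norm at most $C_L\varepsilon$. The second has norm at most $C_L/\rho$. For the third, $\varphi*V=0$ allows us to write
$$\varphi*W(y)=\sum_z\int\varphi(y-x)\Big[\zeta\Big(\frac{x-z}L\Big)-\zeta\Big(\frac{y-z}L\Big)\Big]V(x-z)\,dx.$$
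For given $x$ and $y$, the bracket is nonzero for at most two points $z$, and it is bounded by $C|x-y|/L$. The same formula holds for the derivatives, with $\nabla\varphi$ in place of $\varphi$. Since $\int|x|w(x)\,dx<\infty$, we obtain $\|\varphi*W\|\le C/L$. ∎

**Proof of Lemma 6.5.** The measure $b$ is finite with compact support, $\|\lambda\|$ and $\|\zeta_Z\|$ are bounded uniformly in $L$, and $\lambda\ge1/2$ on the support of the numerator of $A\xi$. This gives $|A\xi|_1\le M\xi^*$, and hence $(A\xi)^*\le M\xi^*$ by (6.5).

With $U=A\xi$, we decompose $\Psi\xi=T_1\xi+T_2\xi+T_3\xi-G$, where
$$\begin{aligned}
T_1\xi&=\varphi*(\xi-\lambda U)=(\varphi-b*\varphi)*(\zeta_Z\xi),\\
T_2\xi(y)&=-\sum_z\int\varphi(y-x)U(x)\,\sigma_z(dx),\\
T_3\xi(y)&=\int\Phi\big(y-x,U(x)\big)\,\mu(dx),\qquad\Phi(y,p)=p\int_0^1\big(\varphi(y)-\varphi(y-tp)\big)\,dt.
\end{aligned}$$
The maps $T_1$ and $T_2$ are linear. By the choice of $\varepsilon_0$,
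$$|T_1\xi|_1\le\varepsilon_0\,w*|\xi|\le\xi^*/6.$$
By (a) and Proposition 5.1,
$$|T_2\xi|_1(y)\le C\varepsilon\sum_z\sup_{x\in Q_z}w(y-x)|U|_1(x)\le C_LM\varepsilon\,\xi^*(y).$$

For $T_3$, note that a ball of radius 2 meets at most $5^d$ cells. Applying (a) to a fixed bump function then shows that the $\mu$-mass of a unit ball is bounded independently of all the parameters. For $|p|\le1$, Proposition 5.1 and (5.1) give
$$|\nabla_p\Phi(y,p)|+|\nabla_p\nabla_y\Phi(y,p)|\le C|p|\,w(y).$$
Since $|A\xi|,|A\xi'|\le M\kappa\le1$, the mean value theorem and (6.6) yield
$$|T_3\xi-T_3\xi'|_1(y)\le CM\kappa\int w(y-x)\,|A(\xi-\xi')(x)|\,\mu(dx)\le CM^2\kappa\,(\xi-\xi')^*(y).$$
Adding the three bounds and using (6.5) completes the proof. ∎

### 6.8. Proof of Propositions 3.2 and 4.2

Let $X$ be given by Proposition 5.4. It is a measurable function of $\mathcal D$. This function commutes with isometries, because $\varphi$, $b$, $\zeta$ and $V$ are radial. By Proposition 5.3, $X$ is stationary and isotropic.

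The points of $Y$ are at least $\delta$ apart and $|\nabla U|\le1/2$, so $X$ has hardcore distance $\delta/2$. Taking expectations in assertion 2 of Proposition 5.4, with $\int f\ne0$, shows that its intensity is $\rho$. Hence $X$ satisfies $\mathcal S(\rho,K)$.

Since $\lambda=0$ on $B(z,R_1)$, the process $Y$ almost surely has no point in these balls. By the bound on $U$, $X$ has no point in $B(z,(R+R_1)/2)$ for any $z\in Z$. The stationary nonempty process $Z$ meets $B(0,(R_1-R)/2)$ with positive probability, and on this event $X\cap B(0,R)=\emptyset$. Thus $R(X)\ge R$.

It remains to prove that $X$ is $\omega$-mixing. For a test function $f$ at $a$, let $X_r(f)$ be the conditional expectation of $X(f)$ given the restriction of $\Pi$ to $B(a,r/2)$. Let $X'$ be obtained by resampling $\Pi$ outside this ball. By Jensen's inequality and Propositions 5.3 and 5.4,
$$E|X(f)-X_r(f)|\le E|X(f)-X'(f)|\le Ce^{-4\omega(r/4)}+Ce^{-cr/2}.$$
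Concavity gives $4\omega(r/4)\ge\omega(r)$. It also shows that $\omega(r)/r$ is nonincreasing, so this ratio tends to 0 by $\mathcal I$. Therefore
$$E|X(f)-X_r(f)|\le Ce^{-\omega(r)}.\tag{6.8}$$

Let $f_i$ and $f'_j$ be as in Definition 1.1. The sets $\bigcup_iB(a_i,r/2)$ and $\bigcup_jB(a'_j,r/2)$ are disjoint, so $\prod_iX_r(f_i)$ and $\prod_jX_r(f'_j)$ are independent. By the hardcore property, all factors are bounded by a common constant. Replacing them one at a time and using (6.8), we obtain
$$\Big|\operatorname{Cov}\Big(\prod_iX(f_i),\prod_jX(f'_j)\Big)\Big|\le2(n+m)\,C^{n+m}e^{-\omega(r)}.$$
After increasing $C$, this is the bound of Definition 1.1. ∎
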